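\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbf X}
\newcommand{\e}{\varepsilon}
\newcommand{\hf}{\tfrac12}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Non-vanishing with characters of fixed order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that, for every even $r\ge4$, a positive proportion of the primitive Dirichlet characters of order $r$ satisfy $L(\frac12,\chi)\neq0$. For quartic characters the proportion exceeds $9.4\%$. We also prove that a positive proportion of cubic Dirichlet $L$-functions have at most a simple zero at the central point.
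\end{abstract}
\maketitle

\section{Introduction and Main results}
No Dirichlet $L$-function is expected to vanish at $\hf$. Soundararajan \cite{So} confirmed this for a positive proportion of the quadratic characters. Baier and Young \cite{BY} found $\gg Q^{6/7-\e}$ nonzero values among the $\asymp Q$ cubic characters of conductor at most $Q$, and asked what can be done for higher orders. The purpose of this article is to obtain positive proportions.

Let $\F_r(Q)$ be the set of primitive Dirichlet characters of exact order $r$ and conductor at most $Q$, and let $\tau$ be the divisor function.

\begin{theorem}\label{thm:even}
Let $r\ge4$ be even and put $b=\tau(r)-2$. Then
\[
\liminf_{Q\to\infty}\frac{\#\{\chi\in\F_r(Q):L(\hf,\chi)\ne0\}}{\#\F_r(Q)}\ \ge\ c_r:=b\int_0^{1/2}\frac{1-2x}{3-2x}\,x^{b-1}dx .
\]
In particular $c_4=\frac12-\log\frac32>0.094$ and $c_6=\frac54-3\log\frac32>0.033$.
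\end{theorem}

This appears to be the first unconditional positive proportion for Dirichlet characters of any fixed order greater than two. The usual obstacle is that Poisson summation over the family does not shorten the second moment, so there is no room for a mollifier. We avoid it as follows. Factor $\chi=\psi\chi_d$, where $\chi_d=\leg{\cdot}{d}$ collects the quadratic components of $\chi$ at odd primes. For even $r$, a positive proportion of $\F_r(Q)$ has $d$ much larger than the conductor of $\psi$. Thus it suffices to average over $d$ alone, provided that this is done uniformly in $\psi$.

Call a nonprincipal character $\xi$ \emph{$D$-regular} if $|L(s,\xi)|^{\pm1}\le(\log D)^{1/100}$ whenever $\Re s\ge1-(\log\log D)^{-2}$ and $|\Im s|\le\log D$. By the classical zero-free region, any fixed $\xi$ is $D$-regular for large $D$.

\begin{theorem}\label{thm:twist}
Let $\psi$ be primitive of conductor $k=D^\kappa\le D$, and suppose that $\psi^2$ is nonprincipal and $D$-regular. Among the squarefree $d\le D$ prime to $2k$, the proportion with $L(\hf,\psi\chi_d)\ne0$ is at least $\frac{1-\kappa}{3+\kappa}-o(1)$ as $D\to\infty$, uniformly in $\psi$.
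\end{theorem}

The proof builds on the method of \cite{So} and the large sieve of \cite{HB}.

\begin{coro}
Let $r\ge4$ be even, and order the primitive characters of order $r$ by the absolute discriminant of the associated cyclic field. Those with $L(\hf,\chi)\neq0$ have lower density at least $1/3$.
\end{coro}
\begin{proof}
The discriminant attached to $\psi\chi_d$ is $d^{r/2}\Delta_\psi$, where $\Delta_\psi\gg k^{2r/3}$. Hence $\sum_\psi\Delta_\psi^{-2/r}$ converges, and we may apply Theorem \ref{thm:twist} to one $\psi$ at a time.
\end{proof}

Positive proportions were previously obtained under GRH for cubic and certain quartic Dirichlet characters \cite{GZ}, and over function fields \cite{DFL}, \cite{Ho}. They are also known for Hecke characters when the ground field has enough roots of unity \cite{DFDS}, \cite{CFD}, \cite{DIPP}.

Cubic characters have no quadratic components, so they need a different argument. For a cubic character $\chi$ of conductor $q$, put $\gamma_q(s)=(q/\pi)^{s/2}\Gamma(s/2)$ and $\Lambda(s,\chi)=\gamma_q(s)L(s,\chi)$.

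\begin{theorem}\label{thm:cubic}
For large $Q$, a positive proportion of the $\chi\in\F_3(Q)$ satisfy $\Lambda'(\hf,\chi)\ne0$ and $L'(\hf,\chi)\neq0$. In particular, $L(s,\chi)$ has at most a simple zero at $\hf$ for these $\chi$.
\end{theorem}

As a tool we prove the following bound. The corresponding estimate in \cite{BY} has $Q^{6/5+\e}$.

\begin{prop}\label{prop:second}
For $Q\ge2$ and real $t$,
\[
\sum_{\chi\in\F_3(Q)}|L(\hf+it,\chi)|^2\ll Q(\log Q)^{1+\e}(1+|t|)^{10}.
\]
\end{prop}

Here we adapt the inflation arguments of Heath-Brown \cite{HB} and Li \cite{Li}, with rational primes in place of squares. This does not give a mollified second moment. However, the terms of size $Q^{1/2-\eta}$ in the approximate functional equation admit a mollifier of length $Q^{c\eta}$. The rest of a long mollifier costs about $\eta^{-1/2}$, while the derivative gains a factor $\eta$. So the mollified derivative is uniformly integrable, and this is enough. The product shape of our mollifier comes from \cite{RS}. Quadratic twists of an elliptic curve lie at the same threshold, and their mean analytic rank was recently treated in \cite{O}; we claim no priority for the general idea of combining derivatives with mollifiers on many scales.

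We do not prove that $L(\hf,\chi)$ itself is nonzero for a positive proportion of cubic characters, and odd orders $r\ge5$ are not treated. Also, Theorem \ref{thm:even} says nothing about the subfamily, of density zero, in which every ramified component has order $r$.

\section{Preliminaries}
The number $\e>0$ is arbitrarily small, and $e(x)=e^{2\pi ix}$.

\subsection{The cubic characters}\label{sec:chars}
Let $\omega=e(1/3)$ and $\OO=\mathbb Z[\omega]$. For $n\in\OO$ and $m\in\mathbb N$, put $\rho_n(m)=\leg nm_3$ if $3\nmid m$, and $\rho_n(m)=0$ otherwise. This is completely multiplicative in each variable, has period $m$ in $n$, and satisfies $\rho_{\bar n}=\overline{\rho_n}$. Hence, for $3\nmid m$, we have $\rho_a(m)=1$ if $a=\sqrt{-3}$ or if $a\in\mathbb Z$ is prime to $m$. The character $\rho_\omega$ is cubic of conductor $9$.

By cubic reciprocity and \cite[Lemma 2.1]{BY}, the primitive cubic characters $\chi$ correspond to the pairs $\pm n\ne\pm1$ with $N(n)$ squarefree and prime to $3$. Here $\chi(m)=\rho_n(m)$ for $3\nmid m$, and the conductor is $N(n)$ or $9N(n)$.

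Let $\X$ be the completely multiplicative random function whose values $\X(p)$ are independent and distributed as $\rho_x(p)$, with $x$ uniform in $\OO/p\OO$. Then $\E\X(a)\overline{\X(b)}=0$ unless $a/b$ is a cube, and $\E|\X(p)|^2=1+O(1/p)$.

\subsection{Gauss sums}
Write $\lambda(x+y\omega)=y$ for real $x,y$. For $k\in\OO$ and $3\nmid ab$, let
\[
G_k(a,b)=\frac1{ab}\sum_{x\in\OO/ab\OO}\rho_x(a)\overline{\rho_x(b)}\,e\leg{\lambda(kx)}{ab}.
\]

\begin{lemma}\label{lem:gauss}
The function $G_k$ is jointly multiplicative in $(a,b)$, and $G_k(1,p)=\overline{G_k(p,1)}=\rho_k(p)$. If $i+j=\nu\ge1$, then
\begin{equation}\label{eq:gauss}
|G_k(p^i,p^j)|\le2p^{\nu-1}\mathbf 1_{p^{\nu-1}\mid k}+p^\nu\mathbf 1_{p^\nu\mid k}.
\end{equation}
\end{lemma}
\begin{proof}
Multiplicativity follows from the Chinese remainder theorem, since the symbol of two coprime rational integers is $1$. The function $f(x)=\rho_x(p^i)\overline{\rho_x(p^j)}$ has period $p$. So $G_k(p^i,p^j)$ vanishes unless $k=p^{\nu-1}k'$, when it equals $p^{\nu-2}\sum_{x\bmod p}f(x)e(\lambda(k'x)/p)$. If $p\mid k'$, this sum is at most $p^2$ in size, and it vanishes if $\nu=1$.

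Suppose that $p\nmid k'$. The kernel of $x\mapsto\lambda(k'x)$ on $\OO/p\OO$ is the $\mathbb F_p$-line through $\overline{k'}$. Since $f(0)=0$ and $f$ is invariant under $\mathbb F_p^\times$, the sum equals $pf(\overline{k'})-\sum f$, where the last sum runs over the $p+1$ lines. This is at most $2p$ in size, and $\sum f=0$ if $\nu=1$.
\end{proof}

\subsection{Poisson summation}
Fix a Schwartz function $W\ge0$ on $\mathbb C$ with $W\ge1$ on the unit disc, such that $\widehat W(u)=\int W(z)e(-\lambda(uz))\,dz$ is supported in $|u|\le1$. The measure gives $\OO$ covolume one. Then
\begin{equation}\label{eq:P3}
\sum_{n\in\OO}\rho_n(a)\overline{\rho_n(b)}\,W\leg n{\sqrt X}=\frac X{ab}\sum_{k\in\OO}G_k(a,b)\widehat W\leg{k\sqrt X}{ab}.
\end{equation}
The term $k=0$ is $X\widehat W(0)\E\X(a)\overline{\X(b)}$.

In the quadratic case, for odd $n$ and $F\in C_c^\infty(\mathbb R)$,
\begin{equation}\label{eq:P2}
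\sum_{d\equiv d_1\ (8)}\leg dnF(d)=\frac1{8\sqrt n}\sum_{h\in\mathbb Z}\eta_h(n)g_h(n)\widehat F\leg h{8n}.
\end{equation}
Here $\eta_h$ is unimodular of period $8$, $\eta_0(1)=1$, and $\sqrt n\,g_h(n)$ is the Gauss sum evaluated in \cite[Lemma 2.3]{So}. Thus $g_h$ is multiplicative, $g_h(p)=\leg hp$, $|g_h(n)|\le\sqrt n$, and $g_h(p^\nu)=0$ unless $p^{\nu-1}\mid h$. Also $g_0(n)=\varphi(n)/\sqrt n$ if $n$ is a square, and $g_0(n)=0$ otherwise.

\subsection{Two standard estimates}
\begin{lemma}\label{lem:density}
Let $K,T\ge1$. With $O((KT)^{1/10})$ exceptions, the primitive characters $\xi$ of conductor at most $K$ satisfy $L(s,\xi)^{\pm1}\ll(\log3KT)^\e$ for $\Re s\ge1-10^{-3}/\log\log(100KT)$ and $|\Im s|\le T$.
\end{lemma}
\begin{proof}
Put $T'=2T+\log^2(3KT)$. By \cite[Theorem 12.2]{Mo}, only $O((K^2T')^{0.03})$ of these $L$-functions vanish in $\Re s\ge0.99$, $|\Im s|\le T'$. For the other nonprincipal $\xi$, the Borel--Carath\'eodory theorem gives $\log L(s,\xi)\ll\log3KT$ for $\Re s\ge0.995$ and $|\Im s|\le T'-2$. Let $y=(\log3KT)^{250}$, and shift $\int\log L(s+z,\xi)\Gamma(z)y^zdz$ to $\Re(s+z)=0.995$. In the stated region this gives
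\[
\log L(s,\xi)\ll1+\sum_pp^{-\Re s}e^{-p/y}\ll\log\log y.\qedhere
\]
\end{proof}

Separating the primes at $\log Q$, we also have
\begin{equation}\label{eq:euler}
\prod_{p\mid q}(1+p^{-\sigma})\ll(\log Q)^\e\qquad(q\le Q,\ \sigma\ge1-1/\log\log Q).
\end{equation}

\begin{lemma}\label{lem:sieve}
Let $\xi$ have modulus $R$ and conductor at most $K$, with $\xi^2$ nonprincipal. Suppose that $1\le R,H,Y\le D^5$, $|c_\ell|\le1$ and $\hf\le\Re s\le1$. Then
\[
\sum_{\substack{0<|h|\le H\\h\equiv0,1\ (4)}}\Big|L\big(s,\xi(\tfrac h\cdot)\big)\sum_{\ell\le Y}\frac{c_\ell}{\sqrt\ell}\leg h\ell\Big|^2\ll D^\e|s|\big(H+Y\sqrt{KH}\big).
\]
\end{lemma}
\begin{proof}
Write $h=h_1g^2h_2$ with $h_1$ squarefree, where $h_2\equiv1\pmod4$ is, up to sign, the product of the primes $p\,\|\,h$ with $p\nmid2R$. Then $h_1\mid2Rg$, so each $g$ allows $O(D^\e)$ values of $h_1$. Fix $g$ and $h_1$. Up to Euler factors of size $D^\e$, our $L$-function is that of a primitive character $\xi_1\leg{h_2}\cdot$ of conductor $\ll KH/g^2$, with $\xi_1$ fixed.

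Apply the approximate functional equation, and remove $h_2$ from its weights by Mellin inversion. After multiplying by the sum over $\ell$, we have polynomials of length $N\ll D^\e|s|Y\sqrt{KH}/g$, with coefficients $a_n\ll n^{-1/2+\e}$. By \cite[Corollary 2]{HB},
\[
\sum_{|h_2|\le H'}\Big|\sum_{n\le N}a_n\leg{h_2}n\Big|^2\ll(H'N)^\e(H'+N)\sum_{n_1n_2=\square}|a_{n_1}a_{n_2}|.
\]
The true length involves only $|s|^{1/2+\e}$, which absorbs the losses in $s$. Take $H'=H/g^2$ and sum over $g$.
\end{proof}

\section{Proof of Theorems \ref{thm:even} and \ref{thm:twist}}
Given $k$, define a multiplicative function $\nu$ on odd integers by $\nu(p)=-1$ for $p\mid k$, $\nu(p^2)=-1$ for $p\nmid k$, and $\nu=0$ on all other prime powers. For odd $d$, the sum $\sum_{a\mid d}\nu(a)$ detects that $d$ is squarefree and prime to $k$. The number of such $d\le D$ is therefore
\begin{equation}\label{eq:count}
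\mathfrak d(k)D+O\Big(\sqrt D\prod_{p\mid k}(1+p^{-1/2})\Big),\qquad\mathfrak d(k)=\frac6{\pi^2}\prod_{p\mid2k}\frac p{p+1}.
\end{equation}

\subsection{Deduction of Theorem \ref{thm:even}}
Let $A(k)$ count the primitive $\psi$ of conductor $k$ such that $\psi^r$ is principal and $\psi$ has no quadratic component at an odd prime. This function is multiplicative. We have $A(p)=(r,p-1)-2$ for $p\nmid r$, and $A$ vanishes on all but finitely many higher prime powers. Since $(r,p-1)=\sum_{e\mid(r,p-1)}\varphi(e)$, the mean of $A(p)$ over primes is $b$. Hence $\sum A(k)\mathfrak d(k)k^{-1-s}$ is asymptotic to a positive multiple of $s^{-b}$ as $s\to0^+$. Karamata's theorem gives
\begin{equation}\label{eq:kar}
\sum_{k\le K}A(k)\mathfrak d(k)/k\sim C(\log K)^b,\qquad C>0.
\end{equation}

For $d>1$, the order of $\psi\chi_d$ is $\operatorname{lcm}(2,\operatorname{ord}\psi)$. The $\psi$ for which this is a proper divisor $r'$ of $r$ contribute $O((\log K)^{\tau(r')-2})$ to \eqref{eq:kar}, which is negligible. Now sum \eqref{eq:count} over $\psi$ with $D=Q/k$. By the standard upper bound for sums of multiplicative functions, the error terms and the terms $d=1$ total $O(Q(\log Q)^{b-1})$. Thus $\#\F_r(Q)\sim CQ(\log Q)^b$.

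Next let $k\le\sqrt Q$. The primitive character inducing $\psi^2$ is ramified at every odd $p\mid k$, and it determines $\psi$ up to $O(k^\e)$ choices. Apply Lemma \ref{lem:density} with $T=\log Q$ and $K\ge\log Q$. It shows that $\psi^2$ is $(Q/k)$-regular for all but $O(K^{1/2})$ of the $\psi$ with $k\le K$. So the irregular $\psi$ contribute only $O((\log\log Q)^b)$ to \eqref{eq:kar}. For the others, write $k=Q^x$. Theorem \ref{thm:twist} applies with $\kappa=x/(1-x)$ and gives the proportion $\frac{1-2x}{3-2x}-o(1)$. Partial summation with \eqref{eq:kar} finishes the proof. \qed

\subsection{The mollified moments}
We turn to Theorem \ref{thm:twist}, and put $\LL=\log D$. Fix a small $\delta>0$. We may assume that $\kappa\le1-4\delta$. Set $\vartheta=\frac{1-\kappa}2-\delta$ and $Y=D^\vartheta$, so that
\begin{equation}\label{eq:Y}
Y\ge D^\delta,\qquad Y\sqrt{kD}=D^{1-\delta}.
\end{equation}
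Let $f(x)=f_0(x/\vartheta)$, where $f_0\in C_c^\infty(-1,1)$ is fixed and $0\le f_0\le f_0(0)=1$. Our mollifier is
\[
\mathcal M(\chi)=\sum_\ell\frac{\mu(\ell)\chi(\ell)}{\sqrt\ell}f\leg{\log\ell}{\LL}.
\]
Fix an odd class $d_0\bmod8$ and a nonzero $\Phi\in C_c^\infty(0,1)$ with $0\le\Phi\le1$. Write $\langle\cdot\rangle$ for the sum over squarefree $d\equiv d_0\pmod 8$ prime to $k$, weighted by $\Phi(d/D)$ and divided by $\frac14\mathfrak d(k)D\int\Phi$.

\begin{lemma}\label{lem:moments}
With $\chi=\psi\chi_d$, we have $\langle L(\hf,\chi)\mathcal M(\chi)\rangle=1+o(1)$ and
\[
\big\langle|L(\hf,\chi)\mathcal M(\chi)|^2\big\rangle=1+(1+\kappa)\int_0^\infty f'(x)^2dx+o(1).
\]
\end{lemma}

Letting $f_0$ approach $1-x$ on $[0,1]$ brings the integral arbitrarily close to $1/\vartheta$. Theorem \ref{thm:twist} then follows from Cauchy's inequality, on letting $\int\Phi\to1$ and $\delta\to0$.

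To prove the lemma, note that the parity $\mathfrak a\in\{0,1\}$ of $\chi$ is constant for $d\equiv d_0\pmod8$. For all such $d$, squarefree or not, define
\begin{align*}
F_1(d)&=\frac{\mathcal M(\chi)}{2\pi i}\int_{(1)}L(\hf+s,\chi)(kD^{1+\delta})^se^{s^2}\frac{ds}s,\\
F_2(d)&=\frac{|\mathcal M(\chi)|^2}{\pi i}\int_{(1)}L(\hf+s,\chi)L(\hf+s,\bar\chi)\leg{kd}\pi^s\frac{\Gamma(\frac14+\frac{\mathfrak a+s}2)^2}{\Gamma(\frac14+\frac{\mathfrak a}2)^2}\frac{ds}s.
\end{align*}
When $d$ is squarefree and prime to $k$, the functional equation gives $F_1=L(\hf,\chi)\mathcal M(\chi)+O(1/D)$ and $F_2=|L(\hf,\chi)\mathcal M(\chi)|^2$. Insert $\sum_{a\mid d}\nu(a)$ and write $d=ad'$. Here $a$ is a square times a divisor of $k$, so $\psi\chi_a$ has conductor at most $k$.

Move the integrals to $\Re s=\e$. By Lemma \ref{lem:sieve} and \eqref{eq:Y}, the terms $a>D^\delta$ contribute to the unnormalized sums
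\[
\ll D^\e\sum_{D^\delta<a\le D}|\nu(a)|\big(D/a+Y\sqrt{kD/a}\big)\ll D^{1-\delta/2+\e}.
\]
There are $O(D^{\delta/2+\e})$ remaining values of $a$. For each of them we expand $F_i$ into a series and apply quadratic reciprocity and \eqref{eq:P2} to the sum over $d'$.

\subsection{Estimating the nonzero frequencies}
Consider $F_2$. Let $n_1,n_2$ be the variables of the $L$-functions and $n_3,n_4$ those of the mollifiers. We sum trivially over their powers of $2$, and expand the factors of period $8$ into characters. Then we localize smoothly to $n_i\asymp N_i$. Up to negligible errors,
\[
N:=N_1N_2N_3N_4\ll kD^{1+\e}Y^2,\qquad0<|h|\le H:=aND^{\e-1}.
\]
Mellin inversion bounds each piece by $D^{1+\e}/(a\sqrt N)$ times an average of
\begin{equation}\label{eq:dual}
\sum_{0<|h|\le H}\Big|\sum_{n_i\text{ odd}}\frac{\xi_1(n_1)\xi_2(n_2)c_3(n_3)c_4(n_4)\,g_h(n_1n_2n_3n_4)}{n_1^{s_1}n_2^{s_2}n_3^{s_3}n_4^{s_4}}\Big|
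\end{equation}
over $\Re s_i=\hf+\e$ and $|s_i|\le D^{\e}$. The series is understood by the analytic continuation given below. The coefficients $c_3,c_4$ are bounded and supported on squarefree integers up to $Y$. The characters $\xi_1,\xi_2$ are real twists of $\psi,\bar\psi$, of conductor at most $8k$.

Write the jointly multiplicative function $g_h(n_1n_2n_3n_4)$ as the Dirichlet convolution, in four variables, of $\prod_i\leg h{n_i}$ with a function $u_h(e_1,\dots,e_4)$. For $p\nmid h$, the local series of $u_h$ is
\[
\Big(1+\leg hp\sum_ix_i\Big)\prod_i\Big(1-\leg hpx_i\Big),
\]
which has no linear terms. If $p^v\|h$ with $v\ge1$, then $u_h$ agrees locally with $g_h$. Its local series then has at most $(v+2)^4$ terms, each at most $1$ in size when $|x_i|\le p^{-1/2}$. Therefore, for squarefree $e\le Y$,
\begin{equation}\label{eq:u}
\sum_{e_1,e_2,e_4}\frac{|u_h(e_1,e_2,e,e_4)|}{(e_1e_2ee_4)^{1/2+\e}}\ll D^\e\frac{(e,h)}e.
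\end{equation}

For fixed $e_1,\dots,e_4$, the series in \eqref{eq:dual} splits into the product of
\[
B_e(h)=L\big(s_1,\xi_1(\tfrac{4h}\cdot)\big)\sum_{\ell\le Y/e}\frac{c_3(e\ell)}{\ell^{s_3}}\leg{4h}\ell,\qquad e=e_3,
\]
and a similar factor in $s_2,s_4$. There are no poles, since $\psi^2$ is nonprincipal. By \eqref{eq:u} and symmetry it suffices to estimate
\[
\sum_{e\le Y}\sum_h\frac{(e,h)}e|B_e(h)|^2\le\sum_{ge'\le Y}\frac1{e'}\sum_{0<|h'|\le H/g}|B_{ge'}(gh')|^2.
\]
Apply Lemma \ref{lem:sieve} to $\xi_1\leg{4g}\cdot$, with $(K,H,Y)$ of size $(kg,H/g,Y/g)$. The inner sum is $\ll D^\e(H+Y\sqrt{kH})/g$. Hence each $a$ contributes
\[
\ll\frac{D^{1+\e}}{a\sqrt N}\big(H+Y\sqrt{kH}\big)\ll D^\e\big(\sqrt N+Y\sqrt{kD}\big)\ll D^{1-\delta+\e}.
\]
For $F_1$ the variables $n_2,n_4$ are absent. The bound for $N$ persists by \eqref{eq:Y}, and we use $|B_e|\le1+|B_e|^2$. In both cases the total is $O(D^{1-\delta/2+\e})$, which is admissible.

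\subsection{Computing the main terms}
At $h=0$, the odd part $n$ of the product of the variables is a square prime to $k$. Completing the sum over $a$ costs $O(D^{1-\delta/2+\e})$, and
\[
\frac{\varphi(n)}{8n}\sum_{(a,2n)=1}\frac{\nu(a)}a=\frac{\mathfrak d(k)}4\prod_{p\mid n}\frac p{p+1}.
\]
So, up to $o(1)$, we obtain $\langle F_i\rangle$ by averaging over real $d$ with weight $\Phi(d/D)$ and replacing $\chi(p)$ by $\psi(p)y_p$, with independent random $y_p$. Here $y_2=\leg2{d_0}$. For odd $p$, the variable $y_p$ is $0$ with probability $1/(p+1)$ and is a uniform sign otherwise.

As in \cite{Po}, write $f(x)=\int\phi(t)e^{-(1+it)x}dt$, with $\phi$ rapidly decreasing. The mollifiers become integrals of $1/L(\hf+z,\chi)$ and $1/L(\hf+z',\bar\chi)$, where $z=(1+it)/\LL$ and $z'=(1+it')/\LL$. The expected values of the resulting ratios of Euler products are
\begin{align*}
Z_1&=\frac{L(1+2s,\psi^2)}{L(1+s+z,\psi^2)}\mathcal A_1,\\
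Z_2&=\frac{\zeta_k(1+2s)\zeta_k(1+z+z')}{\zeta_k(1+s+z)\zeta_k(1+s+z')}\,\frac{L(1+2s,\psi^2)L(1+2s,\bar\psi^2)}{L(1+s+z,\psi^2)L(1+s+z',\bar\psi^2)}\mathcal A_2 .
\end{align*}
Here $\zeta_k$ omits the primes dividing $k$. The $\mathcal A_i$ are holomorphic and uniformly bounded when all real parts exceed $-1/10$. They equal $1$ at the origin, since every local ratio is $1$ there. On $\Re s=1/\LL$ we have $Z_i\ll\LL^8$, so we may restrict to $|t|,|t'|\le\LL^{1/2}$.

Put $\mathcal B_1=Z_1$ and $Z_2=\frac{(s+z)(s+z')}{2s(z+z')}\mathcal B_2$, and let $\theta=\frac12(\log\LL)^{-2}$. Regularity, \eqref{eq:euler} and the classical bounds for $\zeta$ give $\mathcal B_i\ll\LL^{1/20}$ for
\[
|z|,|z'|\le\theta,\qquad-\theta\le\Re s\le1,\qquad|\Im s|\le\LL/3.
\]
By Cauchy's estimate, $\mathcal B_i=1+O(\LL^{-2/5})$ and $\partial_s\mathcal B_i\ll\LL^{1/10}$ at $s=0$, for our $z,z'$. Shift the part $|\Im s|\le\LL/3$ of the contour to $\Re s=-\theta$. Only the residue at $s=0$ survives. For $F_1$ it gives $f(0)+o(1)$. For $F_2$ it gives
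\[
\iint\phi(t)\phi(t')\Big(1+\frac{zz'}{z+z'}\log kd\Big)dt\,dt'+o(1)=1+\frac{\log kd}{\LL}\int_0^\infty f'(x)^2dx+o(1).
\]
This proves Lemma \ref{lem:moments}. \qed

\section{The cubic family}
In this section $\chi$ is a primitive cubic character of conductor $q$ and root number $\epsilon(\chi)$.

\subsection{Proof of Theorem \ref{thm:cubic}}
Let $\LL=\log Q$, let $j_0\ge1000$ be a constant, and define $J$ by $\LL^{19/20}\le2^J<2\LL^{19/20}$. For $j_0\le j\le J$, put $\log y_j=2^{-j}j^{-2}\LL$, and put $y_{J+1}=3$. Let $I_j$ be the set of primes in $(y_{j+1},y_j]$. For large $Q$ we have $\sum_{p\in I_j}1/p\le j$. Define
\[
E_j(\chi)=\sum_\ell\frac{\mu(\ell)\chi(\ell)}{\sqrt\ell},\qquad P_j=\prod_{j\le i\le J}E_i,\qquad P=P_{j_0},
\]
where $\ell$ runs over products of at most $10j$ primes from $I_j$. The length of $P_j$ is at most $Q^{2^{-j}/50}$. Finally, put $\mathcal D(\chi)=\Lambda'(\hf,\chi)/(\LL\gamma_q(\hf))$.

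\begin{lemma}\label{lem:first}
There is an absolute constant $c>0$ such that, for each $j_0$ and large $Q$,
\[
\sum_{Q/2<q\le Q}|\mathcal D(\chi)P(\chi)|\ge cQ.
\]
\end{lemma}

\begin{lemma}\label{lem:ui}
If $Q$ is large in terms of $j_0$, then every set $\mathcal E$ of characters with $Q/2<q\le Q$ satisfies
\[
\sum_{\chi\in\mathcal E}|\mathcal D(\chi)P(\chi)|\le C(j_0)\sqrt{Q\,\#\mathcal E}+O(2^{-j_0/3}Q),
\]
with an absolute implied constant.
\end{lemma}

Take $\mathcal E$ to be the set on which $\mathcal D\ne0$, and take $j_0$ large. The two lemmas give $\#\mathcal E\gg Q$. If $\chi\in\mathcal E$ had $L'(\hf,\chi)=0$, then $\frac{\Lambda'}\Lambda(\hf,\chi)$ would be real and nonzero. But the functional equation makes it purely imaginary. This proves Theorem \ref{thm:cubic}, subject to the lemmas.

\subsection{Proof of Lemma \ref{lem:first}}
Here we sum only over $3\nmid q$. Let $\Phi$ be smooth and supported in $(\hf,1)$. Let $L_m(s)=\sum_{n\equiv1\,(3)}\leg mn_3N(n)^{-s}$, and let $m^\flat$ be the product of the primes $p\ne3$ with $p\,\|\,m$. From \cite[\S4.3 and Lemma 3.2]{BY} we quote, in slightly weakened form,
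\begin{gather}
\sum_{m\le M}m^{-1/2}|L_m(\hf+it)|\ll M^{3/4+\e}(1+|t|),\label{eq:BY1}\\
\sum_\chi\epsilon(\chi)\bar\chi(m)\Phi(q/Q)\ll(Qm)^\e\big(Q^{2/3}m^{1/3}+Q^{5/6}(m^\flat)^{-1/3}\big).\label{eq:BY2}
\end{gather}
By convexity, \eqref{eq:BY1} also holds on the line $\hf+\e$. The constant in \eqref{eq:BY2} depends on finitely many derivatives of $\Phi$.

We claim that, for squarefree $\ell$ and $|\alpha|\le1/\LL$,
\begin{equation}\label{eq:twisted}
\sum_\chi L(\hf+\alpha,\chi)\chi(\ell)\Phi\leg qQ=c_0Q\Big(\int\Phi\Big)\sum_{a\ge1}\frac{h(\ell a)}{(\ell^2a^3)^{1/2+\alpha}}+O(\ell^2Q^{39/40}),
\end{equation}
where $c_0>0$ and $h(m)=\prod_{p\mid m,\ p\equiv1\,(3)}\frac p{p+2}$. Following \cite{BY}, use the approximate functional equation \cite[Theorem 5.3]{IK} with lengths $A=Q^{12/19}$ and $q/A$. Since $\chi(\ell)=\bar\chi(\ell^2)$, the bound \eqref{eq:BY2} shows that the dual sum contributes
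\[
\ll\ell Q^\e\big(Q^{2/3}(Q/A)^{5/6}+Q^{5/6}(Q/A)^{1/6}\big)\ll\ell Q^{37/38+\e}.
\]

For the first sum, observe that $1+\sum_\chi\chi(m)q^{-s}$ is $L_m(s)$ times an Euler product that is uniformly bounded for $\Re s\ge\hf+\e$. It has a pole at $s=1$ only when $m$ is a cube, with residue $c_0h(m)$. We shift the Mellin integral of $\Phi$ to $\hf+\e$. By \eqref{eq:BY1}, the new line contributes $O(\ell^2Q^{1/2+\e}A^{3/4})$. The residues come from $m=\ell^2a^3$, where the cutoff is $1+O((m/A)^{1/10})$. This proves \eqref{eq:twisted}.

Write $P=\sum c_\ell\chi(\ell)\ell^{-1/2}$, so that $|c_\ell|\le1$. Summing \eqref{eq:twisted} against these coefficients produces the series
\[
R(\alpha)=\sum_{\ell,a}c_\ell\,h(\ell a)\,\ell^{-3/2-2\alpha}a^{-3/2-3\alpha}.
\]
Clearly $R'(0)\ll1$. As $Q\to\infty$, we have $c_\ell\to\mu(\ell)\mathbf 1_{(\ell,6)=1}$ for each $\ell$, and so $R(0)\to\sum_{n\mid6^\infty}n^{-3/2}>1$. Now
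\[
\LL\,\mathcal D(\chi)=L'(\hf,\chi)+\big(\hf\LL+\hf\log(q/Q)+\text{const}\big)L(\hf,\chi).
\]
Use \eqref{eq:twisted} for $\Phi(x)$ and $\Phi(x)\log x$, and differentiate in $\alpha$ by Cauchy's formula. We obtain $\sum_\chi\mathcal DP\,\Phi(q/Q)=\hf c_0R(0)Q\int\Phi+O(Q/\LL)$. \qed

\subsection{A mean square over $\OO$}
In this subsection and the next, $Q_0$ is large and $\LL=\log Q_0$. Let $\NN$ be the least number $\ge1$ such that
\begin{equation}\label{eq:N}
\sum_{\chi\in\F_3(Q)}|L(\hf+it,\chi)|^2\le\NN Q(1+|t|)^{10}\qquad(1\le Q\le Q_0,\ t\in\mathbb R).
\end{equation}
It is finite by the convexity bound. Put $S(\chi;w)=\sum_m\chi(m)m^{-1/2}w(m)$. We say that $w$ is \emph{$T$-smooth}, where $T\ge1$, if $x^iw^{(i)}(x)\ll_iT^i$ for all $i\ge0$.

\begin{lemma}\label{lem:poisson}
Let $w$ be $T$-smooth and supported in $(0,M]$. Let $C(\chi)=\sum_{\ell\le Y}c_\ell\chi(\ell)$ with $|c_\ell|\le1$. If $50(MY)^2\le\sqrt{XQ_0}$, then
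\begin{multline*}
\sum_{n\in\OO}W\leg n{\sqrt X}|S(\rho_n;w)C(\rho_n)|^2=X\widehat W(0)\,\E|S(\X;w)C(\X)|^2\\
+O\big(Y^6(M\sqrt X+\LL^\e\NN T^{13}M^2)\big).
\end{multline*}
\end{lemma}
\begin{proof}
Open the square and apply \eqref{eq:P3}. The frequency $k=0$ gives the main term. Fix $\ell_1,\ell_2$, put $\ell=\ell_1\ell_2$, and localize smoothly to $M_i/2\le m_i\le2M_i$, with $M_i\le2M$ a power of $2$. All these variables are prime to $3$. We must estimate
\begin{equation}\label{eq:piece}
\frac X{\ell(M_1M_2)^{3/2}}\sum_{0<N(k)\le H}\ \sum_{m_1,m_2}G_k(m_1\ell_1,m_2\ell_2)\,U_k\Big(\frac{m_1}{M_1},\frac{m_2}{M_2}\Big).
\end{equation}
Here $H=(4M_1M_2\ell)^2/X\le Q_0/9$, and $U_k$ is $T$-smooth in both variables, uniformly in $k$. Write
\[
k=\kappa(\sqrt{-3})^{e}n_1\bar n_2^2\beta^3,
\]
where $\kappa$ is the largest rational divisor of $k$, $e\in\{0,1\}$, $n_2\equiv\beta\equiv1\pmod3$, and $N(n_1n_2)$ is squarefree and prime to $3$.

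Suppose first that $n_1n_2=\pm1$. By Lemma \ref{lem:gauss}, summing $|G_k|$ over $\kappa\le x$ gives at most $x\prod_{p^2\mid m_1m_2\ell}3$. The product is at most $\tau(\ell)^2\sum_{g^2\mid m_1m_2}\tau(g)$, so its mean over $m_1,m_2$ is $O(\tau(\ell)^2)$. Take $x=(H/N(\beta)^3)^{1/2}$ and sum over $\beta$. These $k$ contribute $O(\ell\sqrt{XM_1M_2})$ to \eqref{eq:piece}.

Otherwise $n_1n_2$ corresponds to a cubic character $\chi$ with $q\le9H$. Consider
\[
Z_k=\sum_{m_1,m_2}G_k(m_1\ell_1,m_2\ell_2)m_1^{-s_1}m_2^{-s_2}.
\]
At $p\nmid3\ell\kappa N(\beta)$ its Euler factor is $1+x+y$, with $x=\bar\chi(p)p^{-s_1}$ and $y=\chi(p)p^{-s_2}$. For $\Re s_i\ge\hf$,
\[
1+x+y=\frac{(1-x^2)(1-y^2)(1-xy)}{(1-x)(1-y)}\big(1+O(p^{-3/2})\big).
\]
At any other $p\ne3$, let $p^v\|\kappa$ and $p^u\|\ell$. By \eqref{eq:gauss}, only $\nu\le v+1$ occurs, and $|G_k|\le2p^{(\nu+v)/2}$. So the factor is at most $2(v+2)^2p^{(u+v)/2}$. We may thus move the Mellin integrals of $U_k$ to $s_i=\hf+it_i$, where \eqref{eq:euler} gives
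\[
Z_k\ll\LL^\e(\ell\kappa N(\beta))^{3/5}\left|\frac{L(s_1,\bar\chi)L(s_2,\chi)}{\zeta(s_1+s_2)L(2s_1,\chi)L(2s_2,\bar\chi)}\right|.
\]

Given $\chi$, the frequency $k$ is determined up to four choices by $\kappa$, $\beta$ and the squarefree divisor $N(n_2)$ of $q$. Moreover $\kappa^2N(n_2)N(\beta)^3\le9H/q$. With $\sigma=1-1/\log\LL$, Rankin's trick and \eqref{eq:euler} show that the sum of $(\kappa N(\beta))^{3/5}$ over these $k$ is $\ll\LL^\e(H/q)^\sigma$.

Next, for $K\le Q_0$ we have
\[
\sum_{\chi\in\F_3(K)}\left|\frac{L(\hf+it,\chi)}{L(1+2it,\bar\chi)}\right|^2\ll\LL^\e\NN K(1+|t|)^{10+\e}.
\]
This follows from \eqref{eq:N} and Lemma \ref{lem:density}. For the exceptional characters one uses convexity and the classical bound $1/L(1+2it,\bar\chi)\ll\log(q(2+|t|))$.

Now apply Cauchy's inequality and sum over dyadic $K\le9H$, which costs $O(1/(1-\sigma))$. The Mellin transform of $U_k$ is $\ll\prod_i(1+|t_i|/T)^{-20}$. So these $k$ contribute to \eqref{eq:piece}
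\[
\ll\frac{XH}{M_1M_2}\LL^\e\NN T^{13}\ll\ell^2M_1M_2\LL^\e\NN T^{13}.
\]
Summing over $M_i$ and $\ell_i$ completes the proof.
\end{proof}

To pass from $\rho_n$ to the corresponding $\chi$, we shall use the triangle inequality and the identity
\begin{equation}\label{eq:three}
S(\chi;w)=\sum_{i\ge0}\chi(3)^i3^{-i/2}S(\rho_n;w(3^i\cdot)).
\end{equation}

\subsection{Proof of Proposition \ref{prop:second}}
\begin{lemma}\label{lem:inflate}
Let $1\le Q\le Q_0$, $Z,\Delta\ge1$ and $K\ge100Z^2$. Let $w$ be $T$-smooth and supported in $[e^{-\Delta}M,M]$, with $M\le Z\sqrt Q$. Then
\[
\sum_{\chi\in\F_3(Q)}|S(\chi;w)|^2\ll Q\log K\,\big(K\Delta+\LL^\e\NN T^{13}Z^2/K\big).
\]
\end{lemma}
\begin{proof}
Let $n$ run over the elements attached to $\F_3(Q)$ in Section \ref{sec:chars}. By \eqref{eq:three}, it suffices to bound $\Theta=\sup_{y\ge1}\sum_n|S(\rho_n;w(y\cdot))|^2$. For a prime $K<p\le2K$,
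\[
S(\rho_n;w)=S(\rho_{pn};w)+\rho_n(p)p^{-1/2}S(\rho_n;w(p\cdot)).
\]
The elements $pn$ are distinct and have norm at most $X=4K^2Q$. Averaging over $p$ gives
\[
\Theta\le\frac{2\Theta}K+O\Big(\frac{\log K}K\sup_{y\ge1}\sum_{n\in\OO}W\leg n{\sqrt X}|S(\rho_n;w(y\cdot))|^2\Big).
\]
Apply Lemma \ref{lem:poisson} with $Y=1$. In the expectation only the pairs $m_i=ga_i^3$ survive, so it is $O(\Delta)$.
\end{proof}

If $w$ is $T$-smooth and supported in some interval $[M/2,2M]$, then Mellin inversion and \eqref{eq:N} give directly
\begin{equation}\label{eq:dyadic}
\sum_{\chi\in\F_3(Q)}|S(\chi;w)|^2\ll\NN QT^{12}.
\end{equation}

Now let $T=1+|t|$ and $Q/2<q\le Q\le Q_0$. By \cite[Theorem 5.3 and Proposition 5.4]{IK}, $|L(\hf+it,\chi)|\le2|S(\chi;w_{\sqrt q})|$. Here $w_y(x)=x^{-it}V(x/y)$, and $x^iV^{(i)}(x)\ll_i(1+x/\sqrt T)^{-2}$. Integrating $y\,\partial_yw_y$ between $\sqrt q$ and $\sqrt Q$ reduces us to weights that are independent of $q$ and satisfy
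\[
x^iw^{(i)}(x)\ll_iT^i(1+x/\sqrt{QT})^{-2}.
\]

Cut $w$ smoothly at $Z\sqrt Q$, where $Z=T\LL^\e$. By \eqref{eq:dyadic}, the tail has second moment $\ll T^2Z^{-4}\NN QT^{12}$. To the rest we apply Lemma \ref{lem:inflate}, with $\Delta\ll\LL+\log T$ and $K=100T^6\LL^{5\e}$. After summing over dyadic ranges of $q$, we find
\[
\sum_{\chi\in\F_3(Q)}|L(\hf+it,\chi)|^2\ll QT^{10}\big(\LL^{1+6\e}+\LL^{-\e}\NN\big).
\]
By minimality, $\NN\ll\LL^{1+6\e}+\LL^{-\e}\NN$. For large $Q_0$ the last term is absorbed, and the proposition follows. \qed

\subsection{Proof of Lemma \ref{lem:ui}}
Take $Q_0=Q$, so that $\NN\ll\LL^{1+\e}$. Write $\|F\|^2=Q^{-1}\sum_{\chi\in\F_3(Q)}|F(\chi)|^2$.

Fix a smooth function $\varrho$ with $\varrho''$ even, $\varrho(u)=0$ for $u\le-1$ and $\varrho(u)=u$ for $u\ge1$. Its Laplace transform is $G(s)/s^2$, where $G$ is even and entire and $G(0)=1$. The functional equation gives
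\[
\Lambda'(\hf,\chi)=I-\epsilon(\chi)\bar I,\qquad I=\frac1{2\pi i}\int_{(1)}\Lambda(\hf+s,\chi)G(s)\frac{ds}{s^2}.
\]
Also $\gamma_q(\hf+s)/\gamma_q(\hf)=\int_0^\infty M^sd\nu_q(M)$, for the probability measure
\[
d\nu_q(M)=\frac2{\Gamma(1/4)}\leg{\pi M^2}q^{1/4}e^{-\pi M^2/q}\frac{dM}M .
\]
Since $\nu_q\le2\nu_Q$, it follows that
\[
|\mathcal D(\chi)|\le4\int|D_M(\chi)|\,d\nu_Q(M),\qquad D_M(\chi)=\frac1\LL\sum_m\frac{\chi(m)}{\sqrt m}\varrho\Big(\log\frac Mm\Big).
\]

Apply Lemma \ref{lem:poisson} with $w$ supported near $1$. The $\X(\ell)$ with $\ell$ squarefree are orthogonal, so
\begin{equation}\label{eq:P}
\|P\|^2\ll\LL,\qquad\Big\|\prod_{j_0\le i<j}E_i\Big\|^2\ll\prod_{y_j<p\le Q}\Big(1+\frac1p\Big)\ll j^22^j.
\end{equation}
By \eqref{eq:dyadic}, \eqref{eq:P} and the decay of $\nu_Q$, the range $M>\LL^{1/100}\sqrt Q$ is negligible. Fix $M$ below this bound.

Let $\phi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
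\[
f_{j_0}(u)=u\phi(2^{j_0}u)(1-\phi(u)),\qquad f_j(u)=u\big(\phi(2^ju)-\phi(2^{j-1}u)\big)\quad(j_0<j\le J).
\]
With $u=\log(M/m)/\LL<1$, put $S_j(\chi)=\sum_m\chi(m)m^{-1/2}f_j(u)$. Then
\[
D_M=S_{j_0}+\dots+S_J+S_*,
\]
where $S_*$ has the weight $\LL^{-1}\varrho(\LL u)(1-\phi(2^Ju))$. This weight is $2^{-J}$ times a $1$-smooth function. Lemma \ref{lem:inflate} applies with $\Delta\ll\LL^{1/20}$, $Z=e\LL^{1/100}$ and $K=\LL^{1/2}$. It gives $\|S_*\|^2\ll4^{-J}\LL^{0.56}$, whence
\begin{equation}\label{eq:star}
\|S_*\|\,\|P\|\ll\LL^{-0.17}.
\end{equation}

We claim that, with an absolute constant in the second bound,
\begin{equation}\label{eq:claim}
\|S_{j_0}P\|\ll_{j_0}1,\qquad\|S_jP_j\|^2\ll j^34^{-j}\quad(j_0<j\le J).
\end{equation}
Given this, Cauchy's inequality and \eqref{eq:P} yield $\sum_\chi|S_jP|\ll j^{5/2}2^{-j/2}Q$ for $j>j_0$. Summing over $j$ and adding \eqref{eq:star} gives the second term in Lemma \ref{lem:ui}. The first term comes from $S_{j_0}P$, by Cauchy's inequality on $\mathcal E$.

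It remains to prove \eqref{eq:claim}. The length of $S_j$ is at most $\LL^{1/100}Q^{1/2-2^{-j}}$. So Lemma \ref{lem:poisson} applies with $X=Q$ and $C=P_j$, and its error term is
\[
\ll Q^{1-2^{-j-1}}\ll Q\exp(-\tfrac14\LL^{1/20}).
\]
In view of \eqref{eq:three}, it suffices to prove the bounds for $\E|S_j(\X)P_j(\X)|^2$, uniformly in $M\le Q$.

Let $j>j_0$. With $z=(1+it)/\LL$, Fourier inversion gives
\[
S_j(\X)=\int\check f_j(t)M^zL(\hf+z,\X)\,dt,\qquad\check f_j(t)\ll4^{-j}(1+2^{-j}|t|)^{-20}.
\]
The random series converges in mean square, and $|M^z|\le e$. We shall use the elementary estimate
\begin{equation}\label{eq:mertens}
\sum_{p\le y}\frac{|p^{-z}-1|}p\le2\log(2+|z|\log y)+O(1)\qquad(\Re z\ge0).
\end{equation}

Let $L_i$ be the part of the Euler product of $L(\hf+z,\X)$ over $I_i$, and let $E_i^\xi=\prod_{p\in I_i}(1-\xi\X(p)p^{-1/2})$. For $|\xi|\le2$,
\[
\E|L_iE_i^\xi|^2=\prod_{p\in I_i}\Big(1+\frac{|p^{-z}-\xi|^2}p+O(p^{-3/2})\Big).
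\]
The polynomial $E_i(\X)$ is the sum of the Taylor coefficients of $E_i^\xi$ of degree at most $10i$. Cauchy's estimate on $|\xi|=2$ therefore gives
\[
(\E|L_iE_i|^2)^{1/2}\le\exp\Big(\sum_{p\in I_i}\Big(\frac{|p^{-z}-1|}p+\frac{C}{p^{3/2}}\Big)\Big)+O(2^{-10i}e^{9i/2}),
\]
with $C>0$ absolute. The first term is at least $1$ and the second is $O(10^{-i})$. By \eqref{eq:mertens}, the product over $i\ge j$ is $\ll(2+|z|\log y_j)^2$.

Now expand $\E|S_jP_j|^2$ as a double integral in $t,t'$, and put $v=z+\overline{z'}$. By independence, the primes beyond $y_j$ contribute the factor
\[
\prod_{p>y_j}\big(1+p^{-1-v}+O(p^{-3/2})\big)\ll\Big|\zeta(1+v)\prod_{p\le y_j}(1-p^{-1-v})\Big|\ll\frac{(2+|v|\log y_j)^4}{|v|\log y_j},
\]
again by \eqref{eq:mertens}. Since $|v|\log y_j\asymp2^{-j}j^{-2}(1+|t-t'|)$, we conclude that
\[
\E|S_jP_j|^2\ll j^28^{-j}\iint\frac{(1+2^{-j}|t|)^{-2}(1+2^{-j}|t'|)^{-2}}{1+|t-t'|}\,dt\,dt'\ll j^34^{-j}.
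\]
For $j=j_0$ the same calculation applies, with constants depending on $j_0$. This proves \eqref{eq:claim}, and hence Lemma \ref{lem:ui} and Theorem \ref{thm:cubic}. \qed

\begin{thebibliography}{DFDS}
\bibitem[BY]{BY} Baier, S.; Young, M. P. {\it Mean values with cubic characters.} J. Number Theory 130 (2010), 879--903.
\bibitem[CFD]{CFD} Castillo, C.; de Faveri, A.; Dunn, A. {\it Non-vanishing for quartic Hecke $L$-functions and ranks of elliptic curves.} arXiv:2604.01316.
\bibitem[DFDS]{DFDS} David, C.; de Faveri, A.; Dunn, A.; Stucky, J. {\it Non-vanishing for cubic Hecke $L$-functions.} arXiv:2410.03048.
\bibitem[DFL]{DFL} David, C.; Florea, A.; Lal\'in, M. {\it Non-vanishing for cubic $L$-functions.} arXiv:2006.15661.
\bibitem[DIPP]{DIPP} Diaconu, A.; Ion, B.; Pa\c sol, V.; Popa, A. A. {\it On the second moment and non-vanishing of central values of Hecke $L$-functions of $r$-th order characters.} arXiv:2607.27131.
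\bibitem[GZ]{GZ} Gao, P.; Zhao, L. {\it Bounds for moments of cubic and quartic Dirichlet $L$-functions.} Indag. Math. 33 (2022).
\bibitem[HB]{HB} Heath-Brown, D. R. {\it A mean value estimate for real character sums.} Acta Arith. 72 (1995), 235--275.
\bibitem[Ho]{Ho} Hong, Z. {\it Non-vanishing of primitive cubic, quartic and sextic $L$-functions.} arXiv:2610.15316.
\bibitem[IK]{IK} Iwaniec, H.; Kowalski, E. {\it Analytic Number Theory.} Amer. Math. Soc. Colloq. Publ. 53, 2004.
\bibitem[Li]{Li} Li, X. {\it Moments of quadratic twists of modular $L$-functions.} Invent. Math. 237 (2024), 697--733.
\bibitem[Mo]{Mo} Montgomery, H. L. {\it Topics in Multiplicative Number Theory.} Lecture Notes in Math. 227, Springer, 1971.
\bibitem[O]{O} OpenAI. {\it The mean analytic rank of quadratic twists of elliptic curves.} Preprint, September 2026, github.com/openai/math.
\bibitem[Po]{Po} Polymath, D. H. J. {\it Variants of the Selberg sieve, and bounded intervals containing many primes.} Res. Math. Sci. 1 (2014), Art. 12.
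\bibitem[RS]{RS} Radziwi\l\l, M.; Soundararajan, K. {\it Moments and distribution of central $L$-values of quadratic twists of elliptic curves.} Invent. Math. 202 (2015), 1029--1068.
\bibitem[So]{So} Soundararajan, K. {\it Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$.} Ann. of Math. 152 (2000), 447--488.
\end{thebibliography}
\end{document}
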